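\documentclass[11pt,leqno]{amsart}
\usepackage{enumerate}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rmk}[theorem]{Remark}

\begin{document}

\begin{abstract}
Let $H=-\Delta-x_1+V$ be a Stark Hamiltonian on $L^2(\R^n)$, $n\geq1$, and let $H_0=-\Delta-x_1$. If $V$ is a real symbol that decays like $\la x\ra^{-\mu}$ with $\mu>\frac12$, the wave operators are known to be unitary. We prove that they are bounded and invertible on $L^p(\R^n)$ for all $1\leq p\leq\infty$, using pointwise estimates for the integral kernel produced by each dyadic piece of $V$. There is no smallness assumption and no spectral assumption. It follows that $e^{-itH}$ maps $L^1$ to $L^\infty$ with norm $O(|t|^{-n/2})$. The exponent $\frac12$ is sharp: for $V=\la x\ra^{-\mu}$ with $0<\mu<\frac12$, even the modified wave operators are unbounded on $L^p$ for every $p\neq2$.
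\end{abstract}

\title[Wave operators for Stark Hamiltonians]{On the $L^p$ boundedness of wave operators for Stark Hamiltonians with short range potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The range of $p$ for which the wave operators of $-\Delta+V$ are bounded on $L^p$ is governed by the threshold at zero energy. A constant electric field destroys that threshold, and one may ask what becomes of the $L^p$ theory. Goldberg and Green \cite{GG4} showed how to determine the effect of a threshold eigenvalue from pointwise bounds on the integral kernel of the leading terms. In this paper we also use pointwise kernel bounds, for Stark Hamiltonians. We obtain the full range $1\leq p\leq\infty$ in every dimension, for smooth potentials with any power decay in the short range regime.

Let
$$
H_0=-\Delta-x_1,\qquad H=H_0+V
$$
on $L^2(\R^n)$. Any nonzero constant field is reduced to this one by a rotation and a dilation. We assume that $V$ is real-valued and smooth, and that
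\begin{equation}\label{eq:V}
|\partial^\alpha V(x)|\leq C_\alpha\la x\ra^{-\mu-|\alpha|}\quad\text{for all }\alpha.
\end{equation}
A particle in the field travels a distance $t^2$ in time $t$, so the short range condition is $\mu>\frac12$. Under this condition the strong limits
\begin{equation}
W_\pm=\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}
\end{equation}
exist and are unitary on $L^2(\R^n)$.

Without a field, the study of $L^p$ bounds began with Yajima \cite{Y95}. For sufficiently smooth and rapidly decaying potentials in dimensions $n\geq3$ one has the whole range $1\leq p\leq\infty$ if zero energy is regular; see \cite{BS} for much rougher potentials when $n=3$. A threshold eigenvalue or resonance shrinks the range, to an extent that depends on the vanishing moments of $V\psi$ for zero energy solutions $\psi$, \cite{GG,GG4}. The endpoint questions were recently settled by Cheng, Miao and Yao \cite{CMY2,CMY}. In one dimension the range is generically $1<p<\infty$, \cite{Wed,HY}. Slow decay is a more serious obstruction. Hoshiya and Taira \cite{HT} proved that for $V=-\la x\ra^{-\mu}$ on the line, $0<\mu<2$, the (modified) wave operators are bounded only for $p=2$.

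With a field, the $L^2$ theory goes back to Avron and Herbst \cite{AH}, Herbst \cite{He} and Yajima \cite{Y79}; see \cite{HMS,AIIS} for later developments. Passing to a uniformly accelerated frame removes the field and turns $V$ into a moving potential. Wave operators for certain classes of time dependent potentials were studied on $L^p$ by Soffer and Wu \cite{SW}, but we know of no result that covers accelerated motion. As far as we are aware, the $L^p$ boundedness of $W_\pm$ for $p\neq2$ has been open for Stark Hamiltonians in every dimension, even for $V\in C_c^\infty$.

Our interest in such bounds comes from the identity
\begin{equation}\label{eq:inter}
F(H)=W_\pm F(H_0)W_\pm^*,
\end{equation}
which holds for all Borel functions $F$. By the formula of Avron and Herbst \cite{AH}, the kernel of $e^{-itH_0}$ has modulus $(4\pi|t|)^{-n/2}$. The corresponding bound for $e^{-itH}$ is known for short times from the work of Fujiwara \cite{Fu}, and \eqref{eq:inter} is a way to reach all times. Our main result is the following.

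\begin{theorem}\label{thm:main}
Let $n\geq1$, and let $V$ be real-valued and satisfy \eqref{eq:V} for some $\mu>\frac12$.
\begin{enumerate}[i)]
\item The operators $W_\pm$ and their inverses $W_\pm^*$ extend to bounded operators on $L^p(\R^n)$ for all $1\leq p\leq\infty$.
\item For $2\leq p\leq\infty$ and all $t\neq0$,
$$
\|e^{-itH}\|_{L^{p'}\to L^p}\les|t|^{-n(\frac12-\frac1p)}.
$$
\end{enumerate}
\end{theorem}

Part ii) gives global Strichartz estimates by the theorem of Keel and Tao \cite{KT}. Nothing is assumed about the size of $V$ or about the spectrum of $-\Delta+V$. Potentials with a Coulomb tail are allowed, and so are the potentials of \cite{HT} with $\mu>\frac12$. The condition on $\mu$ cannot be relaxed, see Proposition~\ref{prop:long}. We do use the smoothness of $V$, and the theorem does not cover a Coulomb singularity at the origin.

Since $W_-f=\overline{W_+\bar f}$, it is enough to treat $W=W_+$. For an operator $A$ and $\sigma\in\R$ we write
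\begin{equation}\label{eq:Omega}
\Omega_\sigma(A)=\int_0^\infty e^{it\sigma}e^{itH_0}Ae^{-itH_0}\,dt,\qquad\Omega=\Omega_0,
\end{equation}
so that the leading term of $W-I$ is $i\Omega(V)$. As in \cite{GG4}, we examine the leading terms directly. One writes their kernel $K(x,y)$ as a one-dimensional oscillatory integral, estimates it according to which of two competing parts of the phase is larger, and finishes with the Schur test. In \cite{GG4} the two parts come from $|x|$ and $|y|$, and vanishing moments supply the extra decay needed where they are comparable. Here they come from $|y|^2-|x|^2$ and $y_1-x_1$, and the extra decay is supplied by the acceleration. If $\phi$ is a bump of radius $L$, the outcome is a bound of order $L^{1/2}$ for $\Omega_\sigma(\phi)$, uniformly in $\sigma$.

The uniformity in $\sigma$ allows the estimate to be iterated, because translations commute with $e^{-itH_0}$ up to a phase. Here we use the idea, due to Yajima \cite{Y95} and developed in \cite{BS}, of writing the terms of the Born series as superpositions of elementary operators. To handle slow decay we switch the potential on one dyadic shell at a time, starting from infinity. This expresses $W$ as an infinite product whose $j$th factor differs from the identity by $O(2^{-j(\mu-\frac12)})$ on $L^p$.

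Section~\ref{sec:prelim} sets up this product and states the estimates we need. The kernel bounds and the proof of Theorem~\ref{thm:main} occupy Section~\ref{sec:main}. Section~\ref{sec:long} shows that the decay assumption is sharp. Three lemmas of $L^2$ type are proved in Appendix~\ref{sec:app}.

\section{Preliminary Steps}\label{sec:prelim}

We write $D=-i\nabla$, $\tau_uf=f(\cdot+u)$ and $\hat f(k)=\int e^{-ik\cdot x}f(x)\,dx$. The free evolution preserves the Schwartz class $\cS$ and satisfies
\begin{gather}
e^{itH_0}xe^{-itH_0}=x(t):=x+2tD+t^2e_1,\qquad e^{itH_0}De^{-itH_0}=D+te_1,\label{eq:heis}\\
\tau_ue^{-itH_0}=e^{itu_1}e^{-itH_0}\tau_u.\label{eq:trans}
\end{gather}
It follows from \eqref{eq:heis} that
\begin{equation}\label{eq:weyl}
e^{ik\cdot x(t)}f(x)=e^{i(k\cdot x+t|k|^2+t^2k_1)}f(x+2tk).
\end{equation}

Until the end of Section~\ref{sec:main}, and in the Appendix, we assume without loss that $\frac12<\mu<1$. Fix $\kappa\in(\frac14,\frac\mu2)$, and put $w=\la x\ra^{-\kappa}$ and $\eps=\mu-2\kappa>0$. Let $\chi\in C_c^\infty(\R)$ take values in $[0,1]$, equal $1$ on $[-1,1]$ and vanish outside $[-2,2]$. Set $\chi_j(x)=\chi(2^{-j}|x|)$, and define
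$$
U_1=V,\qquad U_j=(1-\chi_{j-2})V\quad(j\geq2),\qquad V_j=U_j-U_{j+1}.
$$
The $U_j$ satisfy \eqref{eq:V} uniformly, $V_j$ is supported in $|x|\leq2^j$, and
\begin{equation}\label{eq:pieces}
\|V_j(2^j\cdot)\|_{C^M}\les_M2^{-j\mu},\qquad\|w^{-2}U_j\|_\infty\les\eta_j:=2^{-j\eps}.
\end{equation}
For $j\geq1$ let $H_j=H_0+U_j$, so that $H_1=H$. All implicit constants below are independent of $j$.

\begin{lemma}\label{lem:free}
There is $\delta>0$ such that for $0<|\im\zeta|\leq1$,
$$
\|w(H_0-\zeta)^{-1}w\|_{L^2\to L^2}\les\la\re\zeta\ra^{-\delta}.
$$
\end{lemma}

At bounded energies we rely on the following known result.

\begin{theorem}[\cite{He,Y79,HMS,AIIS}]\label{thm:lap}
Let $U$ be real-valued and satisfy \eqref{eq:V} with $\mu>\frac12$. Then $H_0+U$ has no eigenvalues, and for $\kappa>\frac14$ the operators $\la x\ra^{-\kappa}(H_0+U-\zeta)^{-1}\la x\ra^{-\kappa}$ are bounded on $L^2$ uniformly for $\zeta$ in any bounded subset of $\mathbb C\setminus\R$.
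\end{theorem}

By Lemma~\ref{lem:free} and a Neumann series, $w(H_j-\zeta)^{-1}w$ is uniformly bounded as soon as $j$ or $|\zeta|$ is large. Theorem~\ref{thm:lap} covers the remaining cases, so it is bounded uniformly in $j\geq0$ and $\zeta\notin\R$. We may therefore apply Kato's theory of smooth perturbations, \cite{Ka}, \cite[Section XIII.7]{RS4}. It shows that
$$
W_j=\lim_{t\to\infty}e^{itH_j}e^{-itH_0}\qquad(j\geq1)
$$
exists and is unitary, and that
\begin{equation}\label{eq:smooth}
\|we^{-itH_j}f\|_{L^2(\R\times\R^n)}\les\|f\|_2\qquad(j\geq0).
\end{equation}
The dual of \eqref{eq:smooth}, together with Plancherel's theorem in $t$, gives for solutions of $(i\partial_t-H_j)v=F$ on $t\geq0$ the estimate
\begin{equation}\label{eq:apriori}
\|v\|_\cX:=\sup_{t\geq0}\|v(t)\|_2+\|wv\|_{L^2_{t,x}}\les\|v(0)\|_2+\|w^{-1}F\|_{L^2_{t,x}}.
\end{equation}
Every integral of the form \eqref{eq:Omega} that we use converges weakly by these bounds.

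\begin{lemma}\label{lem:chain}
For $j\geq1$,
\begin{equation}\label{eq:chain}
W_j=W_{j+1}(I+iZ_j),\qquad Z_j=\Omega(W_{j+1}^*V_jW_j).
\end{equation}
\end{lemma}

\begin{proof}
For $f,g\in\cS$, the function
$$
\la W_je^{-itH_0}f,W_{j+1}e^{-itH_0}g\ra=\la e^{-itH_j}W_jf,e^{-itH_{j+1}}W_{j+1}g\ra
$$
tends to $\la f,g\ra$ as $t\to\infty$. Its derivative is $-i\la V_jW_je^{-itH_0}f,W_{j+1}e^{-itH_0}g\ra$. Integration over $(0,\infty)$ gives $W_{j+1}^*W_j=I+iZ_j$, and $W_{j+1}$ is unitary.
\end{proof}

We next introduce the Born series of $W_j$. Given $f\in L^2$, let
\begin{equation}\label{eq:ul}
u_0(t)=e^{-itH_0}f,\qquad u_l(t)=-i\int_0^te^{-i(t-s)H_0}U_ju_{l-1}(s)\,ds.
\end{equation}
Then $\|u_l\|_\cX\les(C\eta_j)^l\|f\|_2$ by \eqref{eq:apriori}. The dual of \eqref{eq:smooth} shows that
$$
B_{j,l}^*f=\lim_{t\to\infty}e^{itH_0}u_l(t)
$$
exists, with $B_{j,0}=I$ and $\|B_{j,l}\|_{L^2\to L^2}\les(C\eta_j)^l$. For small real $z$ the preceding discussion applies to the potential $zV$. We have $e^{-it(H_0+zU_j)}f=\sum z^lu_l(t)$ in $\cX$, so the wave operator of $H_0+zU_j$ is $W_j(z)=\sum z^lB_{j,l}$. In particular
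$$
W_j(z)e^{-itH_0}f=e^{-it(H_0+zU_j)}W_j(z)f
$$
is also given by a power series that converges in $\cX$. We may thus compare powers of $z$ in \eqref{eq:chain}. Summing the resulting identities over the shells, we find for $l\geq1$
\begin{equation}\label{eq:bornrec}
B_{j,l}=i\sum_{q\geq j}\ \sum_{l_1+l_2+l_3=l-1}B_{q+1,l_1}\,\Omega\big(B_{q+1,l_2}^*V_qB_{q,l_3}\big),
\end{equation}
with convergence in the operator norm of $L^2$.

The remainder of the Born series is
$$
Y_{j,m}=W_j-\sum_{l<m}B_{j,l}.
$$
We need two facts about it. The first is a crude bound in the norms $\|f\|_{(N)}=\sum_{|\alpha|+|\beta|\leq N}\|x^\beta\partial^\alpha f\|_2$, in which the loss does not depend on $m$. The second is a gain that improves with $m$.

\begin{lemma}\label{lem:schwartz}
For every $N$ there is $N'$, depending only on $N$ and $n$, such that for all $m\geq0$ and $f\in\cS$,
$$
\|Y_{j,m}^*f\|_{(N)}\les_{N,m}\|f\|_{(N')}.
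$$
\end{lemma}

\begin{lemma}\label{lem:gain}
Let $k\geq0$ and $m$ be integers with $(m-k-1)\delta\geq k$. Then
$$
\|\la x\ra^{-k}Y_{j,m}f\|_{H^{2k}}\les_{k,m}\eta_j^{m-k}\|f\|_2.
$$
\end{lemma}

Kernels will be measured as follows. Let $\cB$ be the class of operators of the form
$$
Tf(x)=\int f(x+v)\,\nu_T(x,dv),
$$
where $x\mapsto\nu_T(x,\cdot)$ is a smooth map into the finite complex measures on $\R^n$, with all derivatives bounded. For such maps weak and norm smoothness are equivalent. Using the total variation norm, we put
$$
\|T\|_{j,M}=\max_{|\alpha|\leq M}2^{j|\alpha|}\sup_x\|\partial_x^\alpha\nu_T(x,\cdot)\|.
$$
These norms make $\cB$ complete, increase with $j$, and do not change when $T$ is composed with a translation on either side. The Leibniz rule gives
\begin{equation}\label{eq:algebra}
\|ST\|_{j,M}\les_M\|S\|_{j,M}\|T\|_{j,M}.
\end{equation}
The identity and multiplication by $\chi_j$ have $\|\cdot\|_{j,M}\les_M1$. The central estimate of the paper is this.

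\begin{prop}\label{prop:kernel}
Let $L=2^j$, and let $\phi$ be smooth and supported in $|x|\leq L$. Then $\Omega_\sigma(\phi)\in\cB$, and for all $\sigma\in\R$, $1\leq p\leq\infty$ and $M\geq0$,
$$
\|\Omega_\sigma(\phi)\|_{j,M}+\|\Omega_\sigma(\phi)\|_{L^p\to L^p}\les_ML^{1/2}\|\phi(L\,\cdot)\|_{C^{M+n+3}}.
$$
\end{prop}

\section{Main Estimates for $K(x,y)$}\label{sec:main}

Let $\phi$ be as in Proposition~\ref{prop:kernel}, and let $\Phi=\phi(L\,\cdot)$, normalized by $\|\Phi\|_{C^{n+3}}=1$. By \eqref{eq:weyl} and the substitution $y=x+2tk$, the kernel of $\Omega_\sigma(\phi)$ is
\begin{equation}\label{eq:K}
K(x,y)=\int_0^\infty\frac1{(4\pi t)^n}\,\hat\phi\Big(\frac{y-x}{2t}\Big)\exp\Big(i\frac{|y|^2-|x|^2}{4t}+it\Big(\frac{y_1-x_1}2+\sigma\Big)\Big)\,dt.
\end{equation}
To give this a meaning, let $\beta(s)=\chi(s)-\chi(2s)$ and insert the partition of unity
$$
1=\chi(2L^{-1/2}t)+\sum_{\Lambda=1,2,4,\dots}\beta\big(L^{-1/2}\Lambda^{-1}t\big).
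$$
This produces kernels $K_0$ and $K_\Lambda$, and the associated operators sum weakly to $\Omega_\sigma(\phi)$. We shall prove that
\begin{equation}\label{eq:goal}
\int|K_0(x,y)|\,dy+\sum_\Lambda\int|K_\Lambda(x,y)|\,dy\les L^{1/2}
\end{equation}
uniformly in $x$ and $\sigma$. The first term is at most $L^{1/2}\|\hat\Phi\|_1$, with no use of oscillation; this is the observation of Journ\'e, Soffer and Sogge \cite{JSS}.

For the other terms, substitute $t=L^{1/2}\Lambda s$ and $y=x+2L^{-1/2}\Lambda\omega$. Then
\begin{equation}\label{eq:J}
\int|K_\Lambda(x,y)|\,dy=L^{1/2}\int|J_\Lambda(\omega)|\,d\omega,\qquad J_\Lambda(\omega)=\Lambda\int_{1/2}^2e^{i(a/s+bs)}g(s)\,ds,
\end{equation}
where $g(s)=(2\pi s)^{-n}\beta(s)\hat\Phi(\omega/s)$ and
$$
a=\frac{\omega\cdot x}L+\frac{\Lambda|\omega|^2}{L^{3/2}},\qquad b=\Lambda^2(\omega_1+c),\qquad c=\frac{L^{1/2}\sigma}\Lambda.
$$
Since $\Phi$ is supported in the unit ball, $\|g\|_{C^2}\les\la\omega\ra^{-n-1}$. We now distinguish cases according to the relative size of $a$ and $b$.

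\subsection{Estimates when $|a|>8|b|$ or $|b|>8|a|$}
In these regions the derivative $b-a/s^2$ of the phase is comparable to $|a|+|b|$ on $[\frac12,2]$, and its higher derivatives are $O(|a|)$. Two integrations by parts, or the trivial bound if $|b|\leq1$, give
$$
|J_\Lambda(\omega)|\les\frac\Lambda{\la\omega\ra^{n+1}\la\Lambda^2(\omega_1+c)\ra^2}.
$$
The integral of the right side over $\R^n$ is $O(\Lambda^{-1})$, which is summable in $\Lambda$.

\subsection{Estimates when $|a|\approx|b|$}
Let $E_\Lambda$ be the set of $\omega$ for which $\frac18|b|\leq|a|\leq8|b|$. There the second derivative of the phase is comparable to $|b|$, and van der Corput's lemma \cite{St} yields
\begin{equation}\label{eq:vdc}
|J_\Lambda(\omega)|\les\frac\Lambda{\la\omega\ra^{n+1}|b|^{1/2}}=\frac1{\la\omega\ra^{n+1}|\omega_1+c|^{1/2}}.
\end{equation}
This is integrable, but it does not decay in $\Lambda$. We shall see that $E_\Lambda$ is thin, or $c$ is large, unless $\Lambda$ is close to one of a few special values. For any unit vector $e$ we have
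\begin{equation}\label{eq:elem}
\int_{\R^n}\frac{d\omega}{\la\omega\ra^{n+1}|\omega\cdot e+c|^{1/2}}\les\la c\ra^{-1/2},\qquad\int_{\R^n}\frac{d\omega}{\la\omega\ra^{n+\frac12}|\omega\cdot e+c|^{3/4}}\les1,
\end{equation}
as one sees by integrating first in the directions orthogonal to $e$. Put $\rho=|x|/L$.

If $|c|>1$, which means $\Lambda<L^{1/2}|\sigma|$, the first bound in \eqref{eq:elem} gives
\begin{equation}\label{eq:c1}
\int_{E_\Lambda}|J_\Lambda|\,d\omega\les\Big(\frac\Lambda{L^{1/2}|\sigma|}\Big)^{1/2}.
\end{equation}

Suppose $|c|\leq1$ and $\rho\leq\Lambda^2$. On $E_\Lambda$ we have
$$
|\omega_1+c|\leq8\Lambda^{-2}|a|\les\la\omega\ra^2(\rho\Lambda^{-2}+\Lambda^{-1}).
$$
Multiply \eqref{eq:vdc} by the fourth root of the ratio of the right side to the left. The second bound in \eqref{eq:elem} then gives
\begin{equation}\label{eq:c2}
\int_{E_\Lambda}|J_\Lambda|\,d\omega\les(\rho\Lambda^{-2}+\Lambda^{-1})^{1/4}.
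\end{equation}

Finally suppose $|c|\leq1$ and $\rho>\Lambda^2$, and let $e=x/|x|$. On $E_\Lambda$,
$$
\rho|\omega\cdot e|\leq8|b|+\Lambda|\omega|^2\les\Lambda^2\la\omega\ra^2.
$$
In the same way as before,
$$
|J_\Lambda(\omega)|\les\Big(\frac{\Lambda^2}\rho\Big)^{1/4}\frac1{\la\omega\ra^{n+\frac12}|\omega_1+c|^{1/2}|\omega\cdot e|^{1/4}}.
$$
Using $r^{-1/2}s^{-1/4}\leq r^{-3/4}+s^{-3/4}$ and \eqref{eq:elem}, we obtain
\begin{equation}\label{eq:c3}
\int_{E_\Lambda}|J_\Lambda|\,d\omega\les(\Lambda^2/\rho)^{1/4}.
\end{equation}
Each of \eqref{eq:c1}--\eqref{eq:c3} has a bounded sum over the dyadic $\Lambda$ for which it was derived. This proves \eqref{eq:goal}.

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
The bound \eqref{eq:goal} is one half of the Schur test. The other half follows because $\Omega_\sigma(\phi)^*=\Omega_{-\sigma}(\bar\phi)$, and this gives the $L^p$ estimate.

By \eqref{eq:K}, differentiating $K_0(x,x+v)$ or $K_\Lambda(x,x+v)$ in $x$ with $v$ fixed has the effect of replacing $\phi$ by its derivative. Apply \eqref{eq:goal} to $\partial^\alpha\phi$ and note that
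$$
\|(\partial^\alpha\phi)(L\,\cdot)\|_{C^{n+3}}\leq L^{-|\alpha|}\|\Phi\|_{C^{|\alpha|+n+3}}.
$$
The partial sums of $K_0+\sum K_\Lambda$ therefore obey the stated bound in every norm $\|\cdot\|_{j,M}$. They converge in $L^1_v$ for each $x$, so their limit lies in $\cB$ and obeys the same bounds.
\end{proof}

\subsection{Estimates for the Born terms}
We first extend Proposition~\ref{prop:kernel} to the operators that appear in \eqref{eq:chain} and \eqref{eq:bornrec}.

\begin{prop}\label{prop:sandwich}
Let $S$ and $T$ be bounded on $L^2$, with $\chi_jS,\chi_jT\in\cB$. Then $Z=\Omega(S^*V_jT)$ belongs to $\cB$, and with $M'=M+2n+4$,
$$
\|Z\|_{j,M}+\|Z\|_{L^p\to L^p}\les_M2^{-j(\mu-\frac12)}\|\chi_jS\|_{j,M'}\|\chi_jT\|_{j,M'}
$$
for all $1\leq p\leq\infty$.
\end{prop}

\begin{proof}
Let $L=2^j$. The map $x\mapsto\nu_{\chi_jT}(x,\cdot)$ is supported in $|x|\leq2L$. On the cube $(-\pi L,\pi L)^n$ it has a Fourier series
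$$
\nu_{\chi_jT}(x,\cdot)=\sum_{\ell\in\Z^n}e^{i\ell\cdot x/L}\nu_\ell,\qquad\|\nu_\ell\|\les\la\ell\ra^{-M'}\|\chi_jT\|_{j,M'}.
$$
Let $\nu'_\ell$ be the corresponding measures for $S$, and put $\phi_\ell=e^{i\ell\cdot x/L}V_j$. As $\chi_j=1$ on the support of $V_j$,
$$
S^*V_jT=\sum_{\ell,\ell'}\iint\tau_{-u'}\,\phi_{\ell-\ell'}\,\tau_u\ d\nu_\ell(u)\,d\overline{\nu'_{\ell'}}(u').
$$
Now move the translations through the free evolution using \eqref{eq:trans}. This gives
\begin{equation}\label{eq:structure}
Z=\sum_{\ell,\ell'}\iint\tau_{-u'}\,\Omega_{u_1-u_1'}(\phi_{\ell-\ell'})\,\tau_u\ d\nu_\ell(u)\,d\overline{\nu'_{\ell'}}(u').
\end{equation}
The exchange of integrals is justified by \eqref{eq:smooth}, since
$$
\int_0^\infty|\la\phi_{\ell-\ell'}e^{-itH_0}\tau_uf,e^{-itH_0}\tau_{u'}h\ra|\,dt\les\|f\|_2\|h\|_2
$$
uniformly in all the parameters. By Proposition~\ref{prop:kernel} and \eqref{eq:pieces}, the integrand in \eqref{eq:structure} is $O(L^{\frac12-\mu}\la\ell-\ell'\ra^{M+n+3})$ in both norms. The choice of $M'$ makes the sum converge.
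\end{proof}

\begin{prop}\label{prop:born}
For all $l$ and $M$ we have $B_{j,l}\in\cB$ and $\|B_{j,l}\|_{j,M}\les_{l,M}1$.
\end{prop}

\begin{proof}
We use induction on $l$, for all $j$ and $M$ at once. The case $l=0$ is trivial. In \eqref{eq:bornrec} all of $l_1,l_2,l_3$ are less than $l$, so the three Born terms on the right are bounded in every norm $\|\cdot\|_{q,M}$. By \eqref{eq:algebra} and Proposition~\ref{prop:sandwich}, the $q$th summand is $O(2^{-q(\mu-\frac12)})$ in $\|\cdot\|_{q,M}$. The same is true in $\|\cdot\|_{j,M}$, because $j\leq q$. The series therefore converges in $\cB$ and has the stated bound.
\end{proof}

\subsection{Estimates for the remainder}
Each step of the last induction costs derivatives, so we do not try to sum the Born series in $\cB$. After localization, a remainder of high order can instead be estimated directly.

\begin{prop}\label{prop:local}
For every $M$ we have $\chi_jW_j\in\cB$ and $\|\chi_jW_j\|_{j,M}\les_M1$.
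\end{prop}

\begin{proof}
In view of Proposition~\ref{prop:born}, it suffices to find for each $M$ an $m$ such that $\chi_jY_{j,m}$ has a kernel of class $C^M$ with $\|\chi_jY_{j,m}\|_{j,M}\les1$. Let $L=2^j$, $N=M+n+2$ and $T=Y_{j,m}^*\chi_j$. Lemma~\ref{lem:schwartz} provides $N'$, independent of $m$, such that
$$
\|Tf\|_{(2N)}\les L^{N'}\|f\|_{H^{N'}}.
$$
Choose $k$ with $2k\geq N'+2N+2$. Then choose $m$ so that
$$
(m-k-1)\delta\geq k,\qquad(m-k)\eps\geq N'+k+2M.
$$
The dual of Lemma~\ref{lem:gain} gives
$$
\|Tf\|_2\les L^k\eta_j^{m-k}\|f\|_{H^{-2k}}\leq L^{-N'-2M}\|f\|_{H^{-2k}}.
$$
Integration by parts shows that $\|h\|_{(N)}^2\les\|h\|_2\|h\|_{(2N)}$. If $\hat f$ is supported where $\la\xi\ra\approx\lambda$, we deduce that
$$
\|Tf\|_{(N)}\les L^{-M}\lambda^{-N-1}\|f\|_2.
$$
Summing over dyadic $\lambda\geq1$ gives $\|Tf\|_{(N)}\les L^{-M}\|f\|_{H^{-N}}$.

The kernel $G(x,y)$ of $\chi_jY_{j,m}$ is given by $\overline{G(x,\cdot)}=T\delta_x$, where $\delta_x$ is the point mass at $x$. The map $x\mapsto\delta_x$ has $M+1$ bounded derivatives in $H^{-N}$, and $\|\partial^\beta h\|_1\les\|h\|_{(N)}$ for $|\beta|\leq M+1$. Hence
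$$
\sup_x\int|\partial_x^\alpha\partial_y^\beta G(x,y)|\,dy\les L^{-M},\qquad|\alpha|,|\beta|\leq M+1.
$$
The required bound for $\nu(x,dv)=G(x,x+v)\,dv$ follows.
\end{proof}

\subsection{The Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\chi_jW_{j+1}=\chi_j\chi_{j+1}W_{j+1}$, Proposition~\ref{prop:local} bounds both $\chi_jW_j$ and $\chi_jW_{j+1}$ in $\|\cdot\|_{j,2n+4}$. By Proposition~\ref{prop:sandwich},
$$
\|Z_j\|_{L^p\to L^p}\les2^{-j(\mu-\frac12)},\qquad1\leq p\leq\infty.
$$
Iterating \eqref{eq:chain}, we have
$$
W=W_{j+1}(I+iZ_j)\cdots(I+iZ_1).
$$
Lemma~\ref{lem:gain} with $k=0$ and $m=1$ shows that $W_{j+1}\to I$ in the operator norm of $L^2$. The products $(I+iZ_j)\cdots(I+iZ_1)$ converge in the operator norm of every $L^p$, because $\sum\|Z_j\|_{L^p\to L^p}<\infty$. Their limit agrees with $W$ on $L^2\cap L^p$. Thus $W$ is bounded on every $L^p$, and by duality so is $W^*$. This proves i).

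Part ii) follows from i), the identity \eqref{eq:inter}, and the same estimate for $e^{-itH_0}$.
\end{proof}

\begin{rmk}
The bounds cannot be uniform in the strength of the field. Suppose that $-\Delta+V$ has an eigenvalue, and let $W^E$ be the wave operator for $H^E=-\Delta-Ex_1+V$. Then $\|W^E\|_{L^p\to L^p}\to\infty$ as $E\to0$, for each $p>2$. Otherwise part ii) would hold with a fixed constant along a sequence $E\to0$. The groups $e^{-itH^E}$ converge strongly to $e^{-it(-\Delta+V)}$, since $C_c^\infty$ is a common core. The limiting group would then tend weakly to zero as $t\to\infty$, which an eigenvalue rules out.
\end{rmk}

\section{Remarks On Long Range Potentials}\label{sec:long}

We close by showing that the theorem stops at $\mu=\frac12$. Let $V=\la x\ra^{-\mu}$ with $0<\mu\leq\frac12$. It is known that $W_\pm$ do not exist for such long range potentials \cite{Oz}, and that existence is restored by a scalar phase \cite{Gr}. Put
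$$
\vartheta(t)=\int_0^tV(s^2e_1)\,ds,\qquad\widetilde W=\lim_{t\to\infty}e^{-i\vartheta(t)}e^{itH}e^{-itH_0}.
$$
For $t\geq1$ we have $|V(t^2e_1+y)-V(t^2e_1)|\les t^{-2-2\mu}|y|+t^{-4}|y|^2$. Taking $y=x+2tD$ shows that $\|[V(x(t))-V(t^2e_1)]f\|_2$ is integrable in $t$ for $f\in\cS$. So the strong limit $\widetilde W$ exists by Cook's method, while $W_+$ does not, because $\vartheta(t)\to\infty$. The next result is a Stark counterpart of the unboundedness theorems in \cite{HT}.

\begin{prop}\label{prop:long}
If $V=\la x\ra^{-\mu}$ with $0<\mu<\frac12$, then $\widetilde W$ is unbounded on $L^p(\R^n)$ for every $p\neq2$.
\end{prop}

\begin{proof}
Fix $f_0$ with $\hat f_0\in C_c^\infty$. For large $\rho$ let $\lambda=\rho^{\frac12+\mu}$ and
$$
f=\Gamma_\rho f_0:=\lambda^{n/2}e^{i\rho x_1}f_0(\lambda x).
$$
Define
$$
\Theta(t,\xi)=\int_t^\infty\big[V(2s\xi+s^2e_1)-V(s^2e_1)\big]\,ds,\qquad r_s=2\rho s+s^2.
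$$
Where $|\xi-\rho e_1|\les\lambda$, which includes the support of $\hat f$, we have $|2s\xi+s^2e_1|\geq r_s/2$. Consequently
\begin{equation}\label{eq:Theta}
|\partial_\xi^\alpha\Theta(t,\xi)|\les\int_0^\infty s^{|\alpha|}r_s^{-\mu-|\alpha|}\,ds\les\rho^{1-2\mu-|\alpha|},\qquad|\alpha|\geq1.
\end{equation}
It follows that $h(t)=e^{i\Theta(t,D)}f$ satisfies $\|x^\beta(D-\rho e_1)^\alpha h(t)\|_2\les\lambda^{|\alpha|}$. Differentiating $e^{-i\vartheta(t)}e^{itH}e^{-itH_0}h(t)$, we get
\begin{equation}\label{eq:cook}
\|\widetilde Wf-e^{i\Theta(0,D)}f\|_2\leq\int_0^\infty\big\|[V(x(t))-V(2tD+t^2e_1)]h(t)\big\|_2\,dt.
\end{equation}

We claim that this tends to zero as $\rho\to\infty$. The interval $t\leq1/\rho$ contributes $O(1/\rho)$. For $t>1/\rho$ write $V=V'+V''$ with $V'(y)=\chi(8|y|/r_t)V(y)$. Then $V'(2tD+t^2e_1)h=0$. Since $x(t)=r_te_1+x+2t(D-\rho e_1)$, Chebyshev's inequality gives
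$$
\|V'(x(t))h\|_2\les_N\Big(\frac{1+t\lambda}{r_t}\Big)^N.
$$
The integral of this bound is $O(\rho^{-1}+\rho(\lambda/\rho)^N)$, which tends to zero if $N$ is large. For the other piece, $|\partial^\alpha V''(y)|\les(r_t+|y|)^{-\mu-|\alpha|}$, and a dyadic decomposition gives $\int|k|^q|\widehat{V''}(k)|\,dk\les r_t^{-\mu-q}$ for $q=1,2$. By \eqref{eq:weyl},
$$
\big\|[e^{ik\cdot x(t)}-e^{ik\cdot(2tD+t^2e_1)}]h\big\|_2\les|k|+t|k|^2.
$$
Hence $V''$ contributes $O(r_t^{-1-\mu})$ to the integrand in \eqref{eq:cook}, and $O(1/\rho)$ to the integral. This proves the claim.

By \eqref{eq:Theta}, the function $\xi\mapsto\Theta(0,\rho e_1+\lambda\xi)$ has bounded second derivatives and third derivatives of size $O(\rho^{\mu-\frac12})$, on compact sets. Along a sequence $\rho\to\infty$ it therefore equals an affine function plus $Q(\xi)+o(1)$, where $Q$ is a fixed real quadratic form. By dominated convergence,
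$$
Q(e_1)=2\mu(\mu+1)\int_0^\infty s^2(2s+s^2)^{-\mu-2}\,ds>0.
$$
So, up to translations and unimodular constants that do not depend on $f_0$, the functions $\Gamma_\rho^{-1}\widetilde W\Gamma_\rho f_0$ converge in $L^2$ to $e^{iQ(D)}f_0$.

Conjugation by $\Gamma_\rho$ preserves operator norms on $L^p$. If $\widetilde W$ were bounded on $L^p$, then so would be $e^{iQ(D)}$, by Fatou's lemma. By scaling, $e^{itQ(D)}$ would be bounded uniformly in $t>0$. Testing on a Gaussian shows that this is false for $p<2$, and the case $p>2$ follows by duality.
\end{proof}

We have not determined the range of $p$ for $\widetilde W$ when $\mu=\frac12$. Nor have we tried to find the least regularity of $V$ for which Theorem~\ref{thm:main} is true.

\appendix

\section{Resolvent and Weighted Estimates}\label{sec:app}

Here we prove Lemmas~\ref{lem:free}, \ref{lem:schwartz} and~\ref{lem:gain}.

\begin{proof}[Proof of Lemma~\ref{lem:free}]
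By taking adjoints we may assume $\im\zeta>0$. Write $\lambda=\re\zeta$, and let $h=-\partial_r^2-r$ on $L^2(\R)$. For $r\leq r'$ the symmetric kernel of $(h-\zeta)^{-1}$ is
$$
G(\zeta;r,r')=\pi\Ai(-r-\zeta)\,(\Bi+i\Ai)(-r'-\zeta).
$$
This is entire of finite order in $\zeta$. For real $\zeta=\lambda$, the asymptotics of the Airy functions \cite{AS} give
$$
|G(\lambda;r,r')|\les\la r+\lambda\ra^{-1/4}\la r'+\lambda\ra^{-1/4}.
$$
The function $G$ is also bounded for $\im\zeta\geq1$, since it is the Laplace transform of a function of modulus $(4\pi t)^{-1/2}$. By the Phragm\'en--Lindel\"of principle it is bounded in the upper half plane, and so it is the Poisson integral of its boundary values.

Write $\kappa=\kappa_1+\kappa_2$ with $\kappa_1>\frac14$ and $\kappa_2>0$. Let $\delta_1=2\kappa_1-\frac12\in(0,\frac12)$, and let $q(\zeta)$ be the operator with kernel $\la r\ra^{-\kappa_1}G(\zeta;r,r')\la r'\ra^{-\kappa_1}$. On the real axis its Hilbert--Schmidt norm is bounded by a multiple of
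$$
\int_\R\la r\ra^{-2\kappa_1}\la r+\lambda\ra^{-1/2}\,dr\les\la\lambda\ra^{-\delta_1}.
$$
The Poisson formula then gives $\|q(\zeta)\|\les\la\lambda\ra^{-\delta_1}$ for $0<\im\zeta\leq1$. This settles the case $n=1$.

For $n\geq2$ write $x=(x_1,x')$. Then $\la x_1\ra^{-\kappa_1}(H_0-\zeta)^{-1}\la x_1\ra^{-\kappa_1}$ is the operator-valued multiplier $q(\zeta-|D'|^2)$, so
$$
\|w(H_0-\zeta)^{-1}w\|\les\big\|\la\lambda-|D'|^2\ra^{-\delta_1/2}\la x'\ra^{-\kappa_2}\big\|^2.
$$
If $\lambda\leq2$, the right side is $O(\la\lambda\ra^{-\delta_1})$. If $\lambda>2$, let $\Pi$ be the projection onto the frequencies with $|\lambda-|\xi'|^2|\leq\lambda^{1/4}$. These form a shell of thickness $O(\lambda^{-1/4})$. The trace theorem on spheres gives $\|\Pi\la x'\ra^{-1}\|\les\lambda^{-1/8}$, and by interpolation $\|\Pi\la x'\ra^{-\kappa_2}\|\les\lambda^{-\kappa_2/8}$. Off the shell the multiplier is at most $\lambda^{-\delta_1/8}$. The lemma follows with $\delta=\frac14\min(\delta_1,\kappa_2)$.
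\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:schwartz}]
We use the method of commuting vector fields. Let $\cP=i\partial_t-H_0$, and let
$$
\mathbf u=(e^{-itH_j}f,u_0,\dots,u_{m-1}),
$$
with $u_l$ as in \eqref{eq:ul}. Then $\cP\mathbf u=\mathbf U\mathbf u$, where $\mathbf U$ is $U_j$ times a constant triangular matrix. The function $\mathbf u$ is smooth in $t$ with values in $\cS$, because $U_j(x(t))$ is bounded in each norm $\|\cdot\|_{(N)}$, locally uniformly in $t$. Applying \eqref{eq:apriori} to the components one after another gives
\begin{equation}\label{eq:system}
\|\mathbf v\|_\cX\les_m\|\mathbf v(0)\|_2+\|w^{-1}(\cP-\mathbf U)\mathbf v\|_{L^2_{t,x}}
\end{equation}
for every such vector function $\mathbf v$.

By \eqref{eq:heis}, the operators
$$
X=e^{-itH_0}xe^{itH_0}=x-2tD+t^2e_1,\qquad P=e^{-itH_0}De^{itH_0}=D-te_1
$$
commute with $\cP$, and so does $\partial_t$. Their mutual commutators are $[\partial_t,X]=-2P$, $[\partial_t,P]=-e_1$, and constants. Define the pointwise quantities
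$$
\theta=\frac t{\la x\ra},\qquad G_{b,N}=\sum_{|\beta|\leq b,\ |\alpha|+k\leq N}|X^\beta P^\alpha\partial_t^k\mathbf u|,
$$
with $G_{b,N}=0$ if an index is negative. Let $\mathbf v=X^\beta P^\alpha\partial_t^k\mathbf u$ be one of the terms of $G_{b,N}$. Commuting $P$ with $\mathbf U$ produces a derivative of $\mathbf U$, and commuting $X$ with it produces $t$ times a derivative. So \eqref{eq:V} gives
\begin{equation}\label{eq:comm}
|(\cP-\mathbf U)\mathbf v|\les\la x\ra^{-\mu}\Big(G_{b,N-1}+\sum_{q=1}^b\theta^qG_{b-q,N}\Big).
\end{equation}

The powers of $\theta$ can be removed. Since $D=P+te_1$,
$$
t^2\mathbf v=(i\partial_t+x_1-|P|^2-2tP_1)\mathbf v-\cP\mathbf v.
$$
Together with \eqref{eq:comm} and the commutation relations, this yields
$$
t^2G_{b,N}\les(\la x\ra+t)G_{b,N+2}+\sum_{q=1}^b\theta^qG_{b-q,N}.
$$
Where $\theta\geq1$, divide by $t\la x\ra$ to get
$$
\theta G_{b,N}\les G_{b,N+2}+\sum_{q=1}^b\theta^{q-1}G_{b-q,N}.
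$$
This inequality is trivial where $\theta\leq1$. By induction on $b$ and iteration, for all $q,b,N$ there is $N_1=N_1(q,b,N)$ such that $\theta^qG_{b,N}\les G_{b,N_1}$ pointwise.

Since $\la x\ra^{-\mu}\leq w^2$, the estimates \eqref{eq:system} and \eqref{eq:comm} now give
$$
\|\mathbf v\|_\cX\les\|\mathbf v(0)\|_2+\|wG_{b,N-1}\|_{L^2_{t,x}}+\|wG_{b-1,N_2}\|_{L^2_{t,x}}
$$
with $N_2=N_2(b,N)$. From the equation, $\|\mathbf v(0)\|_2\les\|f\|_{(b+2N)}$. We use induction on $b$ and, for fixed $b$, on $N$. It shows that every $\|\mathbf v\|_\cX$ is bounded by a norm $\|f\|_{(N')}$ whose index does not depend on $m$. In particular
$$
\sup_{t\geq0}\|x^\beta D^\alpha e^{itH_0}\mathbf u(t)\|_2=\sup_{t\geq0}\|X^\beta P^\alpha\mathbf u(t)\|_2\les\|f\|_{(N')}.
$$
As $t\to\infty$, the components of $e^{itH_0}\mathbf u(t)$ converge in $L^2$ to $W_j^*f$ and $B_{j,l}^*f$. The lemma follows by weak lower semicontinuity.
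\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gain}]
We drop the index $j$ from $Y$, $B$, $U$ and $\eta$. For $t\geq0$ let
$$
r_m(t)=e^{-itH_j}f-\sum_{l<m}u_l(t),
$$
and let $r_m(t)=0$ for $t<0$. By Duhamel's formula, for $m\geq1$ and $t\geq0$,
\begin{gather*}
r_m(t)=-i\int_0^te^{-i(t-s)H_0}Ur_{m-1}(s)\,ds,\\
Y_m^*f=-i\int_0^\infty e^{isH_0}Ur_{m-1}(s)\,ds.
\end{gather*}
The transforms $\tilde r_m(\zeta)=\int e^{it\zeta}r_m(t)\,dt$ therefore satisfy $\tilde r_m=-(H_0-\zeta)^{-1}U\tilde r_{m-1}$. By Lemma~\ref{lem:free},
$$
\|w\tilde r_m(\zeta)\|_2\leq\big(C\eta\la\re\zeta\ra^{-\delta}\big)^m\|w\tilde r_0(\zeta)\|_2,\qquad0<\im\zeta\leq1.
$$
Apply Plancherel's theorem and \eqref{eq:smooth}, and let $\im\zeta\to0$. This shows that $wr_m$ lies in $H^k(\R;L^2)$ with norm $O(\eta^m\|f\|_2)$ whenever $m\delta\geq k$.

For $g\in\cS$ we have $e^{-isH_0}H_0^kg=(i\partial_s)^ke^{-isH_0}g$. We pair the formula for $Y_m^*f$ with $H_0^kg$, integrate by parts in $s$, and use \eqref{eq:smooth} again. The result is
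\begin{equation}\label{eq:YH}
\|Y_mH_0^kg\|_2\les\eta^m\|g\|_2\qquad\text{if }(m-1)\delta\geq k.
\end{equation}

It remains to convert powers of $H_0$ into derivatives. Comparing powers of $z$ in $(H_0+zU)W_j(z)=W_j(z)H_0$ gives $H_0B_l=B_lH_0-UB_{l-1}$ for $l\geq1$. We also have $H_0W_j=W_jH_0-UW_j$. Hence, for $m\geq1$ and $g\in\cS$,
$$
-\Delta Y_mg=x_1Y_mg+Y_mH_0g-UY_{m-1}g
$$
in the sense of distributions. Write $[h]_k=\|\la x\ra^{-k}h\|_{H^{2k}}$. Interior elliptic estimates on unit balls give
$$
[Y_mg]_{k+1}\les[Y_mg]_k+[Y_mH_0g]_k+[Y_{m-1}g]_k.
$$
By induction,
$$
[Y_mg]_k\les\sum_{0\leq q,q'\leq k}\|Y_{m-q}H_0^{q'}g\|_2.
$$
When $(m-k-1)\delta\geq k$, each term is $O(\eta^{m-k}\|g\|_2)$ by \eqref{eq:YH}.
\end{proof}

\end{document}
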